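\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sss}{\subsubsection{}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\slf}{\mathfrak{sl}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\Jet}{\mathscr{J}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sU}{\mathsf{U}}
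\newcommand{\vac}{|0\rangle}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\HM}{\operatorname{HM}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{Duality and the center for principal W-algebras in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a simple Lie algebra over an algebraically closed field whose characteristic $p$ exceeds the Coxeter number. We prove Feigin--Frenkel duality for the principal affine W-algebra $\cW_\kappa(\g)$, and we determine its center at every level.

For $\kappa\notin\F_p$ the center is the algebra of functions on a fiber product
$$\Op_G^{\kappa^p-\kappa}\times_{\sB}\Op_{\check G}^{\kappa^{-p}-\kappa^{-1}}$$
of opers on the Frobenius twisted disc for the group $G$ and for its Langlands dual, taken over the invariants of the $p$-curvature. Duality exchanges the two factors. For $\kappa\in\F_p^\times$ the factors collide, and we give generators and a basis of the center. In particular, the center of the Virasoro vertex algebra has infinite rank over its $p$-center.
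\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

\sss Our subject is the principal affine W-algebra over a field of positive characteristic. We answer two basic questions about it: whether Feigin--Frenkel duality holds, and what the center is. The answers are Theorems \ref{Thm:duality} and \ref{Thm:center}, which we state after some background.

\sss Let $G$ be a simple group of adjoint type with Lie algebra $\g$, rank $r$ and Coxeter number $h$. Let $d_1,\ldots,d_r$ be the degrees of its basic invariants, and let $\check G$ be the adjoint group of the Langlands dual Lie algebra $\check\g$. Quantum Drinfeld--Sokolov reduction produces a vertex algebra $\cW_\kappa(\g)$. We shift the level so that $\kappa=0$ is critical, and we use mutually dual invariant forms for $\g$ and $\check\g$.

In characteristic $0$, Feigin and Frenkel proved that $\cW_\kappa(\g)\simeq\cW_{1/\kappa}(\check\g)$ for generic $\kappa$, \cite{FF}. For the extension to all levels see \cite{AFO}. This isomorphism is one of the foundations of the quantum geometric Langlands program. The center of $\cW_\kappa(\g)$ in characteristic $0$ consists of scalars unless $\kappa=0$.

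\sss In characteristic $p$ centers are large. By a theorem of Veldkamp \cite{Ve}, the center of $U(\g)$ is generated by the $p$-center and the Harish-Chandra center. For finite W-algebras, the $p$-center was studied by Goodwin and Topley \cite{GT}, and the analog of Veldkamp's theorem is due to Shu and Zeng \cite{SZ}.

For affine vertex algebras, Arakawa and Wang studied the $p$-center \cite{AW}, and Arakawa, Topley and Villarreal found the center at the critical level \cite{ATV}. Recently Dhillon and Losev discovered that a Harish-Chandra center exists at noncritical levels too \cite{DL}. They identified it with functions on $\check G$-opers on the Frobenius twisted disc, with the level modified by the Artin--Schreier map.

Much less is known about affine W-algebras, which are not considered in \cite{DL}. Jiao, Li and Mu constructed the $p$-center of the Virasoro vertex algebra \cite{JLM}. We know of no determination of the full center at a noncritical level, even for $\g=\slf_2$, and of no proof of duality in characteristic $p$ for general $\g$.

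\sss From now on $\bk$ is an algebraically closed field of characteristic $p>h$, and $\kappa\in\bk$. The definition of $\cW_\kappa(\g)$ needs a comment, because the zeroth BRST cohomology over $\bk$ is too large. Already for $\slf_2$ it contains an extra polynomial algebra in infinitely many variables. We take the subalgebra generated by the cocycles of conformal weight at most $h$. It turns out to be the reduction modulo $p$ of the lattice of all integral cocycles.

\begin{Thm}\label{Thm:duality}
For every $\kappa\in\bk$ the vertex algebra $\cW_\kappa(\g)$ is freely generated by elements of weights $d_1,\ldots,d_r$. For every $\kappa\neq0$ there is an isomorphism of graded vertex algebras
$$\cW_\kappa(\g)\simeq\cW_{1/\kappa}(\check\g).$$
\end{Thm}

\sss Let $t$ be a coordinate on the disc, so that $s=t^p$ is a coordinate on its Frobenius twist. For $\lambda\in\bk$, write $\Op_G^\lambda$ for the scheme of $G$-opers on the twisted disc with leading term $\lambda\partial_s$. The invariant polynomials of the $p$-curvature define the Hitchin--Mochizuki map
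$$\HM:\Op_G^\lambda\rightarrow\sB:=(\h/W)[[s^p]].$$
Its target is the same for $G$ and $\check G$. The definitions are recalled in Section \ref{SS_opers}. A monomial is called \emph{restricted} if all its exponents are less than $p$. Here is our main result.

\begin{Thm}\label{Thm:center}
Let $\kappa\neq0$, and let $Z$ be the center of $\cW_\kappa(\g)$. Set $\hbar=\kappa^p-\kappa$ and $\check\hbar=\kappa^{-p}-\kappa^{-1}$.
\begin{enumerate}
\item There are embeddings of $\bk[\Op_G^{\hbar}]$ and $\bk[\Op_{\check G}^{\check\hbar}]$ into $Z$. The duality of Theorem \ref{Thm:duality} exchanges them.
\item If $\kappa\notin\F_p$, they induce an isomorphism
$$\Spec Z\simeq\Op_G^{\hbar}\times_{\sB}\Op_{\check G}^{\check\hbar},$$
where the two maps to $\sB$ are $\HM$ and $-\kappa^{p^2}\cdot\HM$.
\item For every $\kappa\neq0$ there are elements $\Theta_{i,n}\in Z$ of weight $p(d_i+n-1)$, for $1\leqslant i\leqslant r$ and $n\geqslant1$, whose restricted monomials form a basis of $Z$ over $\bk[\Op_G^{\hbar}]$. If $\kappa\in\F_p^\times$, the two subalgebras in (1) coincide.
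\end{enumerate}
\end{Thm}

At the remaining level, $\kappa=0$, the algebra is commutative, see Remark \ref{Rem:critical}.

\sss For $\g=\slf_2$ the theorem shows that the $p$-center of \cite{JLM} is a small part of the center.

\begin{Cor}\label{Cor:Vir}
Let $p>3$ and $c\in\bk$. The center of the universal Virasoro vertex algebra of central charge $c$ is free over its $p$-center. A basis is given by the restricted monomials in elements $\Theta_1,\Theta_2,\ldots$, where $\Theta_n$ has weight $p(n+1)$ and PBW degree $(p+1)/2$.
\end{Cor}

This is reminiscent of the extra central element in the enveloping algebra of the $p$-dimensional Witt algebra, \cite{Ja}. We note that our results concern principal W-algebras as vertex algebras. We do not treat other nilpotent orbits, completed algebras of modes, or primes $p\leqslant h$.

\subsection{The Heisenberg algebra, revisited}\label{SS_Heis_intro}
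The shape of Theorem \ref{Thm:center} is visible in the abelian case, and the formulas below will be used in the proof.

\sss Consider the Heisenberg vertex algebra $\bk[x_1,x_2,\ldots]$ with annihilation operators $\kappa n\,\partial/\partial x_n$, where $\kappa\neq0$. Its center is generated by $a_n=x_n^p$ and $b_n=x_{pn}$, subject to the relations $a_{pn}=b_n^p$. Set
\begin{equation}\label{eq:AB}
A_n=a_n-b_n,\qquad B_n=a_n-\kappa^{p-1}b_n,\qquad \varepsilon=\kappa^{p-1}-1,\qquad\hbar=\kappa\varepsilon.
\end{equation}
The $A_n$ generate the $p$-center. Dhillon and Losev showed that the $B_n$ generate the Harish-Chandra center, and that the two are exchanged by $\kappa\mapsto1/\kappa$, \cite[Sections 6.3 and 12.1]{DL}.

\sss Expanding both brackets gives
\begin{equation}\label{eq:curvature}
(A_n^p-\hbar^{p-1}A_{pn})-(B_n^p-\varepsilon^{p-1}B_{pn})=\varepsilon^p(b_n^p-a_{pn})=0.
\end{equation}
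The brackets are the coefficients of the $p$-curvatures of $\hbar\partial_s+\sum A_ns^{n-1}$ and $\varepsilon\partial_s+\sum B_ns^{n-1}$. So for $\varepsilon\neq0$ the spectrum of the center consists of pairs of connections with equal $p$-curvature. For $\varepsilon=0$ we have $A_n=B_n$, and one needs the additional generators $(A_n-B_n)/\varepsilon=b_n$.

\subsection{Approach of this paper}

\sss We take the strategy from \cite{DL}. One embeds the algebra of interest into a Heisenberg algebra and bounds the image by an intersection of rank one subalgebras. One then recognizes, in rank one, the classical Miura transform of a Frobenius twisted connection with an Artin--Schreier parameter.

For W-algebras the rank one subalgebras are Virasoro algebras tensored with Heisenberg algebras. In characteristic $0$ this description goes back to \cite{FF}, and a version in families is in \cite{BFN}. We show that it persists in characteristic $p$, which gives Theorem \ref{Thm:duality}.

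\sss The center requires two further ingredients. The first is an upper bound. The symbol of a central element is a function on the arcs of $\h/W$ killed by a certain foliation. Such functions include more than $p$-th powers, and we find all of them by a codimension two argument of the kind used in \cite{Sk}.

The second is that the classical Miura transform of $A$ lies in the Virasoro algebra. We prove this by exploiting the excess of BRST cohomology in characteristic $p$. Duality then gives the same statement for $B$, whose Miura transform is the expression found in \cite[Section 7.7]{DL}. The difference of the two transforms, divided by $\varepsilon$, provides the elements $\Theta_{i,n}$.

Fiber products of moduli of connections over a twisted Hitchin base also appear, for a projective curve and $GL_N$, in the work of Travkin \cite{Tr}.

\subsection{Organization of the paper}
Section \ref{S_arcs} contains the commutative algebra. In Section \ref{S_W} we define $\cW_\kappa(\g)$ and prove Theorem \ref{Thm:duality}. Section \ref{S_bound} bounds the center from above, and Section \ref{S_sl2} treats $\slf_2$. In Section \ref{S_center} we prove Theorem \ref{Thm:center} and Corollary \ref{Cor:Vir}.

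\section{Arc spaces of the Chevalley quotient}\label{S_arcs}
In this section we describe two subalgebras of functions on the arc space of $\h$. They will be the associated graded algebras of $\cW_\kappa(\g)$ and of its center.

\subsection{Notation}\label{SS_notation}

\sss Fix a triangular decomposition $\g=\fn^-\oplus\h\oplus\fn$ and Chevalley generators $e_i,f_i$. Set $\fb=\h\oplus\fn$, $\fb^-=\h\oplus\fn^-$ and $f=\sum f_i$, and let $N\subset G$ be the unipotent subgroup with Lie algebra $\fn$. Fix a nondegenerate invariant form $(\cdot,\cdot)$ defined over $\Z[1/h!]$. Then $c_i:=(\alpha_i^\vee,\alpha_i^\vee)/2$ is a unit of this ring.

We use the form to identify $\h$ with the Cartan subalgebra of $\check\g$, and we give $\check\g$ the invariant form extending that of $\h$. The simple coroots of $\check\g$ are then $\alpha_i^\vee/c_i$, and $\check c_i=1/c_i$.

Let $W$ be the Weyl group and $\sigma_i$ the simple reflections. Set $\fc=\h/W$ and $\fc_i=\h/\langle\sigma_i\rangle$. Let $\Delta\in\bk[\fc]$ be the product of all roots.

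\sss We use the following standard consequences of $p>h$. For the second see \cite[Section 3]{Ri}.
\begin{itemize}
\item[(F1)] We have $\bk[\g]^G=\bk[\h]^W=\bk[P_1,\ldots,P_r]$, with $P_i$ homogeneous of degree $2\leqslant d_i\leqslant h$ and defined over $\F_p$. The Jacobian of the $P_i$ is a nonzero multiple of $\prod_{\alpha>0}\alpha$. The stabilizer of a point of $\h$ is generated by the reflections in the root hyperplanes containing it.
\item[(F2)] The map $\ad f$ is injective on $\fn$. If $\fv$ is a graded complement to $[f,\fn]$ in $\fb$, then $N\times(f+\fv)\rightarrow f+\fb$ and $f+\fv\rightarrow\fc$ are isomorphisms.
\end{itemize}
By (F1), the map $\fc_i\rightarrow\fc$ is \'etale at a general point of the image of $\ker\alpha_i$. At such a point $\Delta$ is a unit times the coordinate $\alpha_i^2$. So $\Delta$ is squarefree.

\sss We write $\Jet X$ for the arc space of $X$, and $\Jet_mX$ for the space of its $\bk[t]/(t^m)$-points. If $X\rightarrow Y$ is \'etale, then $\Jet_mX=X\times_Y\Jet_mY$. Since $\h\rightarrow\fc_i$ and $\h\rightarrow\fc$ are generically \'etale, we get inclusions
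$$S:=\bk[\Jet\fc]\subset\bk[\Jet\fc_i]\subset\bk[\Jet\h].$$

Write the universal arc of $\h$ as $x(t)=\sum_{n\geqslant1}x_nt^{n-1}$. The coordinates of $x_n$ have \emph{degree} $1$ and \emph{weight} $n$. The algebra $S$ is freely generated by the coefficients
$$P_{i,n}:=[t^{n-1}]\,P_i(x(t)),\qquad n\geqslant1,$$
of weight $d_i+n-1$. We write $S_n$ for the part of weight $n$.

\subsection{Reduction to rank one}
The next lemma is from \cite[Section 10.3]{DL}. We include a proof.

\begin{Lem}\label{Lem:intersection}
We have $\bigcap_i\bk[\Jet\fc_i]=S$.
\end{Lem}

\begin{proof}
Let $z$ lie in the intersection, and choose $m$ such that $z$ is a function on $\Jet_m\fc_i$ for all $i$. Then $z$ is $W$-invariant. Over the locus $\Delta(u(0))\neq0$ of jets $u\in\Jet_m\fc$, the map $\Jet_m\h\rightarrow\Jet_m\fc$ is a Galois covering with group $W$. So $z$ is a regular function on this locus.

Every root is conjugate to a simple one. Hence each component of the complementary divisor lies over the image of some $\ker\alpha_i$. Its generic point is the image of a point where $\Jet_m\fc_i\rightarrow\Jet_m\fc$ is \'etale. Since $z$ is regular on $\Jet_m\fc_i$, it has no pole along this component. As $\Jet_m\fc$ is an affine space, $z\in S$.
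\end{proof}

\subsection{Functions killed by exact directions}

\sss Choose coordinates $y_1,\ldots,y_r$ on $\h$ defined over $\F_p$, and set
$$\widetilde P_i=\sum_j\left(\frac{\partial P_i}{\partial y_j}\right)^py_j,\qquad Q_{i,n}=[t^{pn-1}]\,\widetilde P_i(x(t)),\quad n\geqslant1.$$
The polynomial $\widetilde P_i$ is $W$-invariant, because $W$ acts by matrices over $\F_p$. So $Q_{i,n}\in S$.

Put $a(s)=\sum x_n^ps^{n-1}$, where the power is taken in each coordinate, and $b(s)=\sum x_{pn}s^{n-1}$. Then
\begin{equation}\label{eq:symbols}
P_{i,n}^p=[s^{n-1}]\,P_i(a(s)),\qquad Q_{i,n}=[s^{n-1}]\,dP_i|_{a(s)}(b(s)).
\end{equation}
Both elements have weight $p(d_i+n-1)$. Their degrees are $pd_i$ and $p(d_i-1)+1$.

Let $S'\subset S$ be the subalgebra of functions killed by the derivatives in all coordinates of all $x_n$ with $p\nmid n$. By (\ref{eq:symbols}) it contains $P_{i,n}^p$ and $Q_{i,n}$.

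\begin{Prop}\label{Prop:Sprime}
The restricted monomials in the $Q_{i,n}$ form a basis of $S'$ over $\bk[P_{i,n}^p]$.
\end{Prop}

\begin{proof}
Fix $\ell\geqslant1$ and put $m=p\ell$. The $r\ell$ elements $Q_{i,n}$ with $n\leqslant\ell$ are functions on $\Jet_m\fc$. It suffices to prove the statement for functions on $\Jet_m\fc$, for every $\ell$.

\emph{Step 1}. Let $\mathbf{M}$ be the matrix $(\partial\widetilde P_i/\partial P_j)$ with entries in $\bk[\fc]$. We have $\partial\widetilde P_i/\partial y_j=(\partial P_i/\partial y_j)^p$. By the chain rule, $\det\mathbf{M}$ is the $(p-1)$-st power of the Jacobian of the $P_i$. So it is a nonzero multiple of $\Delta^{(p-1)/2}$.

\emph{Step 2}. Let $U\subset\Jet_m\fc$ be the set of jets $u$ with $\Delta(u(t))\not\equiv0\bmod t^2$. Its complement has codimension at least $2$, since $\Delta$ is squarefree. We claim that the differentials $dQ_{i,n}$, $n\leqslant\ell$, are linearly independent at every $u\in U$.

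Suppose $\sum\gamma_{i,n}dQ_{i,n}=0$ at $u$. Form the row vector $\gamma(t)$ with entries $\sum_n\gamma_{i,n}t^{m-pn}$. The relation says that the coefficient of $t^{m-1}$ in $\gamma(t)\mathbf{M}(u(t))v(t)$ vanishes for every $v\in\bk[t]^r$. Hence $\gamma(t)\mathbf{M}(u(t))\equiv0\bmod t^m$.

Multiplying by the adjugate matrix gives $\gamma(t)\det\mathbf{M}(u(t))\equiv0\bmod t^m$. By Step 1 the determinant has order at most $(p-1)/2$, so $\gamma(t)$ is divisible by $t^{m-p+1}$. But its entries have degree at most $m-p$. Thus $\gamma=0$.

\emph{Step 3}. Let $z\in S'$ be a function on $\Jet_m\fc$. At a jet $x$ with $x_1$ regular, the map $\Jet_m\h\rightarrow\Jet_m\fc$ is \'etale. There $dz$ and the $dQ_{i,n}$ lie in the span of the differentials of the $r\ell$ coordinates of $x_p,\ldots,x_{p\ell}$. By Step 2 the $dQ_{i,n}$ form a basis of this span. So $dz$ is a combination of the $dQ_{i,n}$ over the function field of $\Jet_m\fc$.

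\emph{Step 4}. At a point of $U$, complete the $Q_{i,n}$ to a system of \'etale coordinates. The restricted monomials in these coordinates form a basis of the local ring over its subring of $p$-th powers. By Step 3, the derivatives of $z$ in the added coordinates vanish. Therefore $z=\sum_Iz_I^pQ^I$, where $Q^I$ runs over the restricted monomials in the $Q_{i,n}$, and the $z_I$ are regular at our point.

The rational functions $z_I$ are uniquely determined by $z$. So they are regular on $U$, and hence on $\Jet_m\fc$. The proposition follows.
\end{proof}

\section{W-algebras and duality}\label{S_W}
The goal of this section is to define $\cW_\kappa(\g)$ over $\bk$ and to identify it inside a Heisenberg algebra. We set $R=\Z[1/h!][\kappa]$, where $\kappa$ is an indeterminate. A choice of level makes $\bk$ an $R$-algebra. Objects over $R$ carry the subscript $R$, and objects without a subscript are over $\bk$.

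\subsection{Rank one subalgebras}

\sss Let $\pi_R$ be the Heisenberg vertex algebra with generators $\xi\in\h$ and relations
$$[\xi_m,\eta_n]=\kappa(\xi,\eta)\,m\,\delta_{m+n,0},\qquad\xi_0=0.$$
We identify $\pi$ with $\bk[\Jet\h]$ by $\xi_{-n}\vac=(\xi,x_n)$. For $n>0$, the operator $\xi_n$ differentiates $x_n$ in the direction $\kappa n\xi$. The translation operators $T^{(j)}$ combine into the ring homomorphism $\sum_jz^jT^{(j)}$ sending $x(t)$ to $x(t+z)$.

We filter $\pi$ by degree. The \emph{symbol} $\bar v$ of $v\in\pi$ is its top degree component. Suppose $w$ and $v$ have degrees $d$ and $e$, and $n\geqslant0$. By Wick's formula, $w_{(-n-1)}v$ has degree at most $d+e$, with component $(T^{(n)}\bar w)\bar v$ in that degree, while $w_{(n)}v$ has degree at most $d+e-2$.

The center of a vertex algebra consists of the vectors killed by all $w_{(n)}$ with $n\geqslant0$. For a central vector $z\in\pi$, the operator $z_{(-1)}$ is ordinary multiplication by $z$.

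\sss Put $\kappa_i=c_i\kappa$ and
$$\omega_i=\left(\tfrac14(\alpha^\vee_i)_{-1}^2+\tfrac{\kappa_i-1}{2}(\alpha^\vee_i)_{-2}\right)\vac.$$
Let $V_{i,R}\subset\pi_R$ be the vertex subalgebra generated by $\omega_i$ and by the $\xi_{-1}\vac$ with $\xi\in\ker\alpha_i$.

\begin{Lem}\label{Lem:Vi}
In each weight, $V_{i,R}$ is a direct summand of $\pi_R$. Its base change $V_i\subset\pi$ satisfies $\gr V_i=\bk[\Jet\fc_i]$.
\end{Lem}

\begin{proof}
Write $Y(\omega_i,z)=\sum\omega_{i,n}z^{-n-2}$. These modes commute with $\xi_n$ for $\xi\in\ker\alpha_i$, and $[\omega_{i,m},\omega_{i,n}]$ equals $\kappa_i(m-n)\omega_{i,m+n}$ plus a scalar. So $V_{i,R}$ is spanned by the ordered monomials in $\omega_{i,-n}$, $n\geqslant2$, and $\xi_{-n}$, $n\geqslant1$, applied to the vacuum.

Over any residue field of $R$, their symbols are the monomials in the free generators of the algebra of functions on $\Jet\fc_i$. In particular they stay linearly independent. Both claims follow.
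\end{proof}

\subsection{Drinfeld--Sokolov reduction}\label{SS_DS}

\sss We recall the reduced BRST complex $(C,\sd)$ from \cite[Section 15.2]{FBZ}. It is a differential vertex superalgebra, freely generated by even currents $J^v$, $v\in\fb^-$, of cohomological degree $0$, and odd fields $\psi^\alpha$, $\alpha>0$, of cohomological degree $1$. The subalgebra $C^0$ is the affine vertex algebra of $\fb^-$ for the form $\kappa(\cdot,\cdot)$.

The defining formulas involve only $\kappa$, the form, and the structure constants of $\g$. So they define a complex $C_R$ of free $R$-modules. Killing the currents $J^v$ with $v\in\fn^-$ gives the \emph{Miura map} $\mu:C^0_R\rightarrow\pi_R$.

The differential preserves the conformal weight. Here $J^v$ has weight $1+j$ if $v$ has height $-j$, and $\psi^\alpha$ has weight $\operatorname{ht}\alpha$. Weight spaces have finite rank.

The \emph{Kazhdan filtration} assigns to each creation mode of a generator the weight of that generator. The associated graded complex $\gr C$ is the Chevalley complex of $\fn[[t]]$ with coefficients in $\bk[\Jet(f+\fb)]$. The map $\gr\mu$ is restriction to $\Jet(f+\h)\simeq\Jet\h$.

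\sss We use the following theorem at the generic level in characteristic $0$, see \cite{FF} and \cite[Theorem 15.1.9 and Section 15.4]{FBZ}.

\begin{Thm}[Feigin--Frenkel]\label{Thm:FF}
Over $\Q(\kappa)$, the kernel of $\sd$ on $C^0$ has dimension $\dim S_n$ in weight $n$. The Miura map sends this kernel isomorphically onto the intersection of the subalgebras $V_i$.
\end{Thm}

\begin{defi}
The W-algebra $\cW_\kappa(\g)$ over $\bk$ is the vertex subalgebra of $C^0$ generated by the cocycles of weight at most $h$.
\end{defi}

\subsection{Main result}

\begin{Thm}\label{Thm:Miura}
For every $\kappa\in\bk$ the following hold.
\begin{enumerate}
\item $\cW_\kappa(\g)$ is freely generated by elements $w^1,\ldots,w^r$ of weights $d_1,\ldots,d_r$ with symbols $P_{1,1},\ldots,P_{r,1}$. It is spanned by the images of the cocycles in $C^0_R$.
\item $\mu$ maps $\cW_\kappa(\g)$ isomorphically onto $\bigcap_iV_i$, and $\gr\bigcap_iV_i=S$.
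\end{enumerate}
\end{Thm}

\begin{proof}
Let $R'$ be the localization of $R$ at the kernel of $R\rightarrow\bk$.

\emph{Step 1}. By (F2), $\Jet(f+\fb)\simeq\Jet N\times\Jet\fc$, compatibly with the action of $\Jet N$ and with weights. So $\gr C$ is the tensor product of $S$ with the de Rham complex of $\Jet N$.

The coordinates on $\Jet N$ have positive weights. Contraction with the Euler vector field shows that the de Rham complex is acyclic in each weight prime to $p$. Therefore, in weight $n\leqslant h$, the complex $C$ has no higher cohomology and $\gr H^0(C)=S_n$.

Since $R'$ is local, it follows that every cocycle of weight at most $h$ over its residue field lifts to a cocycle in $C^0_{R'}$. Choose cocycles $w^i\in C^0_{R'}$ of weight $d_i$ whose reductions have symbols $P_{i,1}$.

\emph{Step 2}. Let $M\subset C^0_{R'}$ be the span of the ordered monomials in the modes $w^i_{(-n)}$, $n\geqslant1$, applied to the vacuum. Over $\bk$ their symbols are the monomials in the $P_{i,n}$. So in weight $n$ the module $M$ is a direct summand of $C^0_{R'}$ of rank $\dim S_n$.

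It consists of cocycles. By Theorem \ref{Thm:FF} it is therefore the whole kernel of $\sd$ on $C^0_{R'}$, and in particular a vertex subalgebra. Its base change $M_\bk\subset C^0$ is generated by the $w^i$, and it contains all cocycles of weight at most $h$ by Step 1. So $M_\bk=\cW_\kappa(\g)$, which proves (1).

\emph{Step 3}. By Theorem \ref{Thm:FF}, $\mu(M)$ lies in each $V_i$ after passing to $\Q(\kappa)$. By Lemma \ref{Lem:Vi} the same is true over $R'$, and hence over $\bk$.

The restriction of $S$ to $\Jet\h$ is injective. So $\mu$ is injective on $M_\bk$, and $\gr\mu(M_\bk)=S$. On the other hand, Lemmas \ref{Lem:Vi} and \ref{Lem:intersection} give
$$\gr\bigcap_iV_i\subset\bigcap_i\bk[\Jet\fc_i]=S.$$
Weight spaces are finite dimensional, so (2) follows.
\end{proof}

From now on we regard $\cW_\kappa(\g)$ as a subalgebra of $\pi$.

\begin{proof}[Proof of Theorem \ref{Thm:duality}]
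The first claim is part of Theorem \ref{Thm:Miura}. Let $\kappa\neq0$, and mark the objects attached to $(\check\g,1/\kappa)$ with a check. The assignment
\begin{equation}\label{eq:phi}
\varphi:\check\pi\rightarrow\pi,\qquad\xi_n\mapsto-\xi_n/\kappa,
\end{equation}
is an isomorphism of vertex algebras. It sends the current of the coroot $\alpha_i^\vee/c_i$ to that of $-\alpha_i^\vee/\kappa_i$. Since $\check\kappa_i=1/\kappa_i$, we get $\varphi(\check\omega_i)=\omega_i/\kappa_i^2$. The hyperplanes $\ker\alpha_i$ are the same for $\g$ and $\check\g$. So $\varphi(\check V_i)=V_i$, and we conclude by Theorem \ref{Thm:Miura}(2).
\end{proof}

\section{An upper bound for the center}\label{S_bound}
Here $\kappa\neq0$, and $Z$ denotes the center of $\cW_\kappa(\g)$.

\subsection{Symbols of central elements}

\begin{Prop}\label{Prop:bound}
We have $\gr Z\subset S'$. In particular, $Z$ is zero in the weights $1,\ldots,2p-1$.
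\end{Prop}

\begin{proof}
Let $z\in Z$ have degree $e$. Its symbol $\bar z$ lies in $S$ by Theorem \ref{Thm:Miura}.

\emph{Step 1}. Fix $i$ and $n\geqslant0$, and consider the component of degree $d_i+e-2$ in $w^i_{(n)}z=0$. It comes from the terms of the field of $P_i(x_1)$ that contain exactly one annihilation operator.

Write $\nabla P_i$ for the gradient with respect to our form. Those terms differentiate $x_m$ in the direction $\kappa m\,[t^m]\big(t^n\nabla P_i(x(t))\big)$, for all $m\geqslant1$. So $\bar z$ is killed by the vector field on $\Jet\h$ whose value at $x$ is
$$\partial_t\big(t^n\,\nabla P_i(x(t))\big)\in\h[[t]].$$

\emph{Step 2}. Let $x$ be an arc with $x_1$ regular. By (F1), the series $\nabla P_i(x(t))$ form a basis of $\h[[t]]$ over $\bk[[t]]$. The differential of $\bar z$ at $x$ is a continuous functional on $\h[[t]]$, so by Step 1 it kills $\partial_t\h[[t]]$. This subspace contains $t^{m-1}\h$ whenever $p\nmid m$. Such arcs are dense, hence $\bar z\in S'$.

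The last claim follows from Proposition \ref{Prop:Sprime}, since $P_{i,n}^p$ and $Q_{i,n}$ have weight at least $2p$.
\end{proof}

\section{The case of $\slf_2$}\label{S_sl2}
In this section $\g=\slf_2$ with $(\alpha^\vee,\alpha^\vee)=2$, and $\kappa\neq0$. We write $x_n$ for the coordinate $\alpha^\vee_{-n}\vac$. So $\cW:=\cW_\kappa(\slf_2)$ is the subalgebra of $\pi=\bk[x_1,x_2,\ldots]$ generated by $\omega=\frac14x_1^2+\frac{\kappa-1}{2}x_2$.

\subsection{Main result}
Recall that $A_n=x_n^p-x_{pn}$ and $\hbar=\kappa^p-\kappa$.

\begin{Prop}\label{Prop:sl2}
The element $\frac14A_1^2+\frac{\hbar}{2}A_2$ lies in $\cW$.
\end{Prop}

We first find such an element with an unknown coefficient of $A_2$, and then determine the coefficient.

\subsection{BRST cocycles in characteristic $p$}

\sss The complex $C$ is generated by even fields $H,F$ and an odd field $\psi$. We expand each of them in the powers $z^{-n-1}$. The nonzero brackets are
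$$[H_m,H_n]=2\kappa m\,\delta_{m+n,0},\qquad[H_m,F_n]=-2F_{m+n},\qquad[H_m,\psi_n]=-2\psi_{m+n}.$$
The differential is given by
$$\sd H=2\psi,\qquad\sd F=-{:}H\psi{:}-\kappa\,\partial\psi,\qquad\sd\psi=0.$$
The subalgebra $\cW\subset C^0$ is generated by the cocycle $F+\frac14{:}HH{:}+\frac{\kappa-1}{2}\partial H$. The Miura map kills $F$ and sends $H$ to the current of $\alpha^\vee$.

\begin{Lem}\label{Lem:cocycles}
The operators $\mathbf{A}_n:=H_{-n}^p-H_{-pn}$, $n\geqslant1$, and $F_{-1}^p$ commute with $\sd$ and with all modes of $H$ and $F$.
\end{Lem}

\begin{proof}
For an even operator $X$ in characteristic $p$ we have
$$[X^p,Y]=(\ad X)^pY,\qquad[\sd,X^p]=(\ad X)^{p-1}[\sd,X].$$
Hence $[H_{-n}^p,F_m]=-2F_{m-pn}$ and $[\sd,H_{-n}^p]=2\psi_{-pn}$. These agree with the brackets of $H_{-pn}$. Both $H_{-n}^p$ and $H_{-pn}$ commute with all $H_m$. This settles the case of $\mathbf{A}_n$.

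The operator $(\ad F_{-1})^2$ kills all modes of $H$, $F$, $\psi$ and ${:}H\psi{:}$. Since $p-1\geqslant2$, the case of $F_{-1}^p$ follows.
\end{proof}

\begin{Lem}\label{Lem:existence}
There is $\gamma\in\bk$ such that $\frac14A_1^2+\gamma A_2\in\mu(\cW)$.
\end{Lem}

\begin{proof}
\emph{Step 1}. Let $x_n$ and $u_n$ be the symbols of $H_{-n}\vac$ and of the $(n-1)$-st divided derivative of the generator of $\cW$. They freely generate $\gr C^0$. In these coordinates
$$\gr\sd=2\sum_n\psi_{-n}\,\partial/\partial x_n.$$
So the kernel of $\gr\sd$ on $\gr C^0$ is $\bk[u_n,x_n^p]$.

Let $w$ run over the monomial basis of $\cW$, and let $\mathbf{A}^I$ run over all monomials in the $\mathbf{A}_n$. The vectors $\mathbf{A}^Iw$ are cocycles by Lemma \ref{Lem:cocycles}, and their symbols form a basis of $\bk[u_n,x_n^p]$. Hence they form a basis of the kernel of $\sd$ on $C^0$.

\emph{Step 2}. The vector $F_{-1}^p\vac$ is a cocycle of weight $2p$, and $\mathbf{A}_n$ has weight $pn$. By Step 1,
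\begin{equation}\label{eq:decomposition}
F_{-1}^p\vac=w+\mathbf{A}_1w'+\beta\,\mathbf{A}_1^2\vac-\gamma\,\mathbf{A}_2\vac,
\end{equation}
where $\beta,\gamma\in\bk$, and $w,w'\in\cW$ have weights $2p$ and $p$.

Apply $v_{(n)}$, with $v\in\cW$ and $n\geqslant0$. By Lemma \ref{Lem:cocycles} we get $v_{(n)}w+\mathbf{A}_1v_{(n)}w'=0$, so $v_{(n)}w'=0$ by Step 1. Thus $w'$ is a central element of $\cW$ of weight $p$. By Proposition \ref{Prop:bound}, $w'=0$.

\emph{Step 3}. The left side of (\ref{eq:decomposition}) has Kazhdan degree $2p$ and symbol $(u_1-\frac14x_1^2)^p=u_1^p-\frac14x_1^{2p}$. The component of the right side in that degree lies in $\beta x_1^{2p}+\bk[u_n]$. So $\beta=-\frac14$. Now apply $\mu$, which kills the left side. We obtain $\mu(w)=\frac14A_1^2+\gamma A_2$.
\end{proof}

\subsection{The linear term}

\begin{proof}[Proof of Proposition \ref{Prop:sl2}]
\emph{Step 1}. Over $\Q(\kappa)$, consider the Virasoro mode $D=\omega_{1}/\kappa$, where $Y(\omega,z)=\sum\omega_nz^{-n-2}$. It preserves the subalgebra generated by $\omega$. It acts on the polynomial ring $\pi$ as the derivation
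$$Dx_n=nx_{n-1},\qquad\text{where }x_0:=-2(\kappa-1).$$
Hence $\exp(\tau D)$ is the ring homomorphism
$$x_n\mapsto\sum_{j=0}^n\binom nj\tau^jx_{n-j},$$
which is defined over $R$. By Lemma \ref{Lem:Vi}, its coefficients in $\tau$ preserve $V_{1,R}$. So over $\bk$ they preserve $V_1=\cW$.

\emph{Step 2}. Over $\bk$ we have $x_0^p-x_0=-2\hbar$. By Lucas' theorem, the homomorphism of Step 1 acts by
$$A_1\mapsto A_1-2\hbar\tau^p,\qquad A_2\mapsto A_2+2\tau^pA_1-2\hbar\tau^{2p}.$$
Apply it to the element of Lemma \ref{Lem:existence} and take the coefficient of $\tau^p$. We find $(2\gamma-\hbar)A_1\in\cW$.

The symbol $x_1^p$ of $A_1$ is odd under $x\mapsto-x$, so it does not lie in $S$. Therefore $A_1\notin\cW$, and $\gamma=\hbar/2$.
\end{proof}

\begin{Ex}
Let $p=3$ and $L_n=\omega_n/\kappa$. The central charge is $1$. A direct computation gives
$$\kappa^2\,(L_{-3}^2-L_{-4}L_{-2}-L_{-6})\vac=x_1^3x_3+(1+\kappa^2)x_3^2+(\kappa-1)x_2^3+(\kappa^2-\kappa)x_6.$$
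The right side is visibly central in $\pi$. It is not in the $p$-center of the Virasoro algebra, whose part of weight $6$ is spanned by $L_{-2}^3\vac$.
\end{Ex}

\section{Computation of the center}\label{S_center}
In this section $\g$ is arbitrary, and $\kappa\neq0$ except in Remark \ref{Rem:critical}.

\subsection{Opers}\label{SS_opers}

\sss For $\lambda\in\bk$, let $\Op_G^\lambda$ be the quotient of $\lambda\partial_s+f+\fb[[s]]$ by the gauge action of $\Jet N$. By (F2) and the usual induction on height, the action is free and $\lambda\partial_s+f+\fv[[s]]$ is a slice. So $\bk[\Op^\lambda_G]$ is freely generated by the coefficients of the series $P_i(f+v(s))$, where $\lambda\partial_s+f+v(s)$ is the representative in the slice.

For $y\in\h[[s]]$, let $\sU_i^\lambda(y)$ be the value of this series on the oper $\lambda\partial_s+f+y$. Its coefficients are polynomials over $\F_p$ in $\lambda$ and the coefficients of $y$.

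Multiplying an oper by $z\in\bk^\times$ and conjugating by $\rho^\vee(z)$ identifies $\Op_G^\lambda$ with $\Op_G^{z\lambda}$. It follows that
\begin{equation}\label{eq:homogeneous}
\sU_i^{z\lambda}(zy)=z^{d_i}\,\sU_i^\lambda(y),\qquad\sU_i^\lambda(y)=P_i(y)+\lambda\,\mathsf{R}_i(\lambda,y),
\end{equation}
where $\mathsf{R}_i$ has degree at most $d_i-1$ in the coefficients of $y$. In particular, pullback to $\h[[s]]$ is injective on $\bk[\Op_G^\lambda]$. We write $\check\sU_i^\lambda$ and $\check{\mathsf{R}}_i$ for the analogs for $\check G$, formed with the same $P_i\in\bk[\h]^W$.

\sss\label{SSS_rank_one_opers} Fix a simple root $\alpha_j$. The gauge transformation by $\exp(-\frac12\alpha_j(y)e_j)$ takes $\lambda\partial_s+f+y$ to $\lambda\partial_s+f+y'+v_je_j$, where
$$y'=y-\tfrac12\alpha_j(y)\alpha_j^\vee,\qquad v_j=\tfrac14\alpha_j(y)^2+\tfrac\lambda2\,\partial_s\alpha_j(y).$$
So each coefficient of $\sU_i^\lambda(y)$ is a polynomial in the coefficients of $v_j$ and of the series $(\xi,y)$ with $\xi\in\ker\alpha_j$.

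\sss The $p$-curvature of $\lambda\partial_s+X$ is $(\lambda\partial_s+X)^p-\lambda^p\partial_s^p\in\g[[s]]$. Gauge transformations conjugate it. So its invariant polynomials are functions on $\Op_G^\lambda$, and they define the Hitchin--Mochizuki map $\HM$, cf.\ \cite{JP}.

For $X=f+y$ the $p$-curvature lies in $\fb^-[[s]]$. If $y=\sum y_ns^{n-1}$, Jacobson's formula shows that its component in $\h$ is
$$\Psi^\lambda(y)=\sum_{n\geqslant1}(y_n^p-\lambda^{p-1}y_{pn})\,s^{p(n-1)}.$$
Therefore $\HM$ takes values in $\sB=\fc[[s^p]]$, and it is given on $\lambda\partial_s+f+y$ by the series $P_i(\Psi^\lambda(y))$. The identification $\Op_G^\lambda\simeq\Op_G^{z\lambda}$ multiplies $\HM$ by $z^p$.

Write $\sU^\lambda_{i,n}$ for the coefficient of $s^{n-1}$ in $\sU_i^\lambda$, and $E_{i,n}$ for the coefficient of $s^{p(n-1)}$ in $P_i(\Psi^\lambda)$. Give $\sU^\lambda_{i,n}$ degree $d_i$. This agrees with the degree in $y$, because the top components of the $\sU^\lambda_{i,n}$ are algebraically independent. Comparing top components in $y$, we get
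\begin{equation}\label{eq:HM_leading}
E_{i,n}=(\sU^\lambda_{i,n})^p+\text{terms of degree less than }pd_i\quad\text{in }\bk[\Op_G^\lambda].
\end{equation}

\subsection{Construction of central elements}

\sss With $a(s)$ and $b(s)$ as in (\ref{eq:symbols}), and $\varepsilon,\hbar$ as in (\ref{eq:AB}), set
$$A(s)=a(s)-b(s),\qquad B(s)=a(s)-\kappa^{p-1}b(s)=A(s)-\varepsilon\,b(s).$$
These are $\h$-valued series whose coefficients are central in $\pi$. Define
$$U_{i,n}=\sU^{\hbar}_{i,n}(A),\qquad\check U_{i,n}=\check\sU^{\varepsilon}_{i,n}(B).$$
By (\ref{eq:symbols}) and (\ref{eq:homogeneous}), both have symbol $P_{i,n}^p$. Both have weight $p(d_i+n-1)$.

\begin{Prop}\label{Prop:central}
The elements $U_{i,n}$ and $\check U_{i,n}$ lie in $Z$.
\end{Prop}

\begin{proof}
They are central in $\pi$. By Theorem \ref{Thm:Miura}, we need to show that they lie in $V_j$ for every $j$.

\emph{Step 1}. For $\xi\in\ker\alpha_j$ defined over $\F_p$, the coefficients $(\xi_{-n}^p-\xi_{-pn})\vac$ of $(\xi,A(s))$ lie in $V_j$.

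Next put $A^j(s)=(\alpha_j^\vee,A(s))=c_j\,\alpha_j(A(s))$. We have $c_j\hbar=\kappa_j^p-\kappa_j$. So for $y=A$ and $\lambda=\hbar$, the series $v_j$ of \S\ref{SSS_rank_one_opers} satisfies
$$c_j^2\,v_j(s)=\tfrac14A^j(s)^2+\tfrac{\kappa_j^p-\kappa_j}{2}\,\partial_sA^j(s).$$
By Proposition \ref{Prop:sl2} at level $\kappa_j$, the constant term $v_j(0)$ lies in $V_j$.

\emph{Step 2}. By Lucas' theorem, the ring homomorphism $\sum_mz^mT^{(m)}$ sends $A(s)$ to $A(s+z^p)$. Hence $T^{(pn)}v_j(0)$ is the coefficient of $s^n$ in $v_j(s)$, and all these coefficients lie in $V_j$.

The elements of $V_j$ that are central in $\pi$ are closed under ordinary multiplication. So \S\ref{SSS_rank_one_opers} gives $U_{i,n}\in V_j$.

\emph{Step 3}. Apply this result to $(\check\g,1/\kappa)$, and transport it by the isomorphism $\varphi$ of (\ref{eq:phi}). We have $\varphi(\check A)=-\kappa^{-p}B$ and $\check\hbar=-\kappa^{-p}\varepsilon$. By (\ref{eq:homogeneous}),
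\begin{equation}\label{eq:exchange}
\varphi\big(\check\sU^{\check\hbar}_{i,n}(\check A)\big)=(-\kappa^{-p})^{d_i}\,\check U_{i,n}.
\end{equation}
So $\check U_{i,n}\in V_j$ as well.
\end{proof}

\sss We now let the level vary over $O=\F_p[\kappa^{\pm1}]$. By (\ref{eq:homogeneous}),
$$\frac{\sU_i^\hbar(A)-\check\sU_i^\varepsilon(B)}{\varepsilon}=\frac{P_i(A)-P_i(A-\varepsilon b)}{\varepsilon}+\kappa\,\mathsf{R}_i(\hbar,A)-\check{\mathsf{R}}_i(\varepsilon,B).$$
The right side has coefficients in $\pi_O$. Define $\Theta_{i,n}$ to be its coefficient of $s^{n-1}$. We use the same notation for its specialization at any $\kappa\in\bk^\times$, including the zeros of $\varepsilon$.

\begin{Lem}\label{Lem:Theta}
For every $\kappa\in\bk^\times$, the element $\Theta_{i,n}$ lies in $Z$ and has symbol $Q_{i,n}$.
\end{Lem}

\begin{proof}
Apply Proposition \ref{Prop:central} over an algebraic closure of $\F_p(\kappa)$. It shows that $\Theta_{i,n}$ lies in $V_j$ over that field. By Lemma \ref{Lem:Vi} it lies in $V_{j,O}$, so every specialization lies in $V_j$. It is also a polynomial in the coefficients of $a$ and $b$. Hence it lies in $Z$.

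The coefficients of $A$ and $B$ have degree $p$, and those of $b$ have degree $1$. The terms $\mathsf{R}_i$ and $\check{\mathsf{R}}_i$ have degree at most $p(d_i-1)$. The first term is $dP_i|_A(b)$ plus terms of degree at most $p(d_i-2)+2$. So the top component has degree $p(d_i-1)+1$ and equals $dP_i|_a(b)$. Now use (\ref{eq:symbols}).
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{Thm:center}]
We identify $\Op_{\check G}^{\check\hbar}$ with $\Op_{\check G}^{\varepsilon}$ by rescaling with $z=-\kappa^p$. This turns $-\kappa^{p^2}\cdot\HM$ into $\HM$.

\emph{Step 1}. By Proposition \ref{Prop:central}, evaluation at $A$ and at $B$ defines homomorphisms from $\bk[\Op_G^\hbar]$ and $\bk[\Op_{\check G}^\varepsilon]$ to $Z$. They are injective, since the symbols $P_{i,n}^p$ are algebraically independent. Duality exchanges them by (\ref{eq:exchange}). This proves (1).

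\emph{Step 2}. Consider the products $U^K\Theta^I\in Z$, where $U^K$ is any monomial in the $U_{i,n}$ and $\Theta^I$ is a restricted monomial in the $\Theta_{i,n}$. By Lemma \ref{Lem:Theta} and Proposition \ref{Prop:Sprime}, their symbols form a basis of $S'$. By Proposition \ref{Prop:bound}, $\gr Z\subset S'$. Hence these products form a basis of $Z$.

If $\kappa\in\F_p^\times$, then $\varepsilon=\hbar=0$ and $A=B$, so $U_{i,n}=\check U_{i,n}$. This proves (3).

\emph{Step 3}. Let $\kappa\notin\F_p$, so that $\varepsilon\neq0$. By (\ref{eq:curvature}), applied to each coordinate, we have $\Psi^\hbar(A)=\Psi^\varepsilon(B)$. So the two embeddings agree on $\bk[\sB]$, and they define a homomorphism
$$\widetilde Z:=\bk[\Op_G^\hbar]\otimes_{\bk[\sB]}\bk[\Op_{\check G}^\varepsilon]\longrightarrow Z.$$

By (\ref{eq:HM_leading}) and induction on the degree, the restricted monomials in the $\check\sU^\varepsilon_{i,n}$ span $\bk[\Op_{\check G}^\varepsilon]$ over $\bk[\sB]$. So they span $\widetilde Z$ over $\bk[\Op_G^\hbar]$. By the binomial formula, the same is true of the restricted monomials in the elements
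$$(\sU^\hbar_{i,n}\otimes1-1\otimes\check\sU^\varepsilon_{i,n})/\varepsilon.$$
These elements map to the $\Theta_{i,n}$. By Step 2, our homomorphism therefore takes a spanning set over $\bk[\Op_G^\hbar]$ bijectively to a basis. So it is an isomorphism, which proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Vir}]
Choose $\kappa\neq0$ with $c=13-6\kappa-6/\kappa$. By Theorem \ref{Thm:Miura}, $\cW_\kappa(\slf_2)$ is the universal Virasoro vertex algebra with conformal vector $\omega/\kappa$, whose central charge is $c$.

Its $p$-center is generated by the central vectors $L_{-n}^p\vac$ for $p\nmid n$ and $(L_{-n}^p-L_{-pn})\vac$ for $p\mid n$, where $n\geqslant2$, see \cite{JLM}. Their symbols are nonzero multiples of $P_{1,n-1}^p$. So they can replace the $U_{1,n}$ in Step 2 of the preceding proof.

Finally, $\widetilde P_1$ is a nonzero multiple of $P_1^{(p+1)/2}$. This gives the PBW degree of $\Theta_n:=\Theta_{1,n}$.
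\end{proof}

\begin{Rem}\label{Rem:critical}
For $\kappa=0$ the algebra $\pi$ is commutative, so $\cW_0(\g)$ is its own center. Apply \S\ref{SSS_rank_one_opers} to $\check G$ with $\lambda=-1$, the coordinate $t$, and $y=x(t)$. Then $v_j(0)=\omega_j$. So the coefficients of $\check\sU_i^{-1}(x)$ lie in $\bigcap_jV_j$, and their symbols are the $P_{i,n}$. By Theorem \ref{Thm:Miura}, $\cW_0(\g)$ is the algebra of functions on $\check G$-opers on the untwisted disc. This is the same answer as for the Harish-Chandra center of the affine vertex algebra at the critical level, \cite{ATV,DL}.
\end{Rem}

\begin{thebibliography}{FBZ}

\bibitem[AFO]{AFO} M.~Aganagic, E.~Frenkel, A.~Okounkov, \emph{Quantum $q$-Langlands correspondence}, Trans. Moscow Math. Soc. 79 (2018).

\bibitem[ATV]{ATV} T.~Arakawa, L.~Topley, J.~Villarreal, \emph{The centre of the modular affine vertex algebra}, preprint (2023).

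\bibitem[AW]{AW} T.~Arakawa, W.~Wang, \emph{Modular affine vertex algebras and baby Wakimoto modules}, Proc. Sympos. Pure Math. 92 (2016).

\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg, H.~Nakajima, \emph{Instanton moduli spaces and $\mathscr{W}$-algebras}, Ast\'erisque 385 (2016).

\bibitem[DL]{DL} G.~Dhillon, I.~Losev, \emph{Affine Harish-Chandra center in positive characteristic}, arXiv:2609.23560.

\bibitem[FF]{FF} B.~Feigin, E.~Frenkel, \emph{Duality in $W$-algebras}, Internat. Math. Res. Notices 1991, no.~6.

\bibitem[FBZ]{FBZ} E.~Frenkel, D.~Ben-Zvi, \emph{Vertex algebras and algebraic curves}, 2nd ed., Math. Surveys Monogr. 88, Amer. Math. Soc., 2004.

\bibitem[GT]{GT} S.~Goodwin, L.~Topley, \emph{Modular finite $W$-algebras}, Int. Math. Res. Not. (2019).

\bibitem[Ja]{Ja} N.~N.~Jakovlev, \emph{The center of the enveloping algebra of a Witt algebra}, Funct. Anal. Appl. 6 (1972).

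\bibitem[JLM]{JLM} X.~Jiao, H.~Li, Q.~Mu, \emph{Modular Virasoro vertex algebras and modular affine vertex algebras}, J. Algebra 519 (2019).

\bibitem[JP]{JP} K.~Joshi, C.~Pauly, \emph{Hitchin--Mochizuki morphism, opers and Frobenius-destabilized vector bundles over curves}, Adv. Math. 274 (2015).

\bibitem[Ri]{Ri} S.~Riche, \emph{Kostant section, universal centralizer, and a modular derived Satake equivalence}, Math. Z. 286 (2017).

\bibitem[SZ]{SZ} B.~Shu, Y.~Zeng, \emph{Centers and Azumaya loci for finite $W$-algebras in positive characteristic}, Math. Proc. Cambridge Philos. Soc. 173 (2022). See also arXiv:2603.06940.

\bibitem[Sk]{Sk} S.~Skryabin, \emph{Invariants of finite group schemes}, J. London Math. Soc. 65 (2002).

\bibitem[Tr]{Tr} R.~Travkin, \emph{Quantum geometric Langlands correspondence in positive characteristic: the $GL_N$ case}, Duke Math. J. 165 (2016).

\bibitem[Ve]{Ve} F.~D.~Veldkamp, \emph{The center of the universal enveloping algebra of a Lie algebra in characteristic $p$}, Ann. Sci. \'Ecole Norm. Sup. 5 (1972).

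\end{thebibliography}

\end{document}
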